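\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}

\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\bdd}{bdd}
\DeclareMathOperator{\Cb}{Cb}
\DeclareMathOperator{\SU}{SU}

\def\Ind#1#2{#1\setbox0=\hbox{$#1x$}\kern\wd0\hbox to 0pt{\hss$#1\mid$\hss}\lower.9\ht0\hbox to 0pt{\hss$#1\smile$\hss}\kern\wd0}
\def\ind{\mathop{\mathpalette\Ind{}}}
\def\Notind#1#2{#1\setbox0=\hbox{$#1x$}\kern\wd0\hbox to 0pt{\mathchardef\nn=12854\hss$#1\nn$\kern1.4\wd0\hss}\hbox to 0pt{\hss$#1\mid$\hss}\lower.9\ht0\hbox to 0pt{\hss$#1\smile$\hss}\kern\wd0}
\def\nind{\mathop{\mathpalette\Notind{}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
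\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Plane Curves, Indiscernible Sequences and the Koponen Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the theorem of Baldwin, Freitag and Mutchnik, conjectured by Koponen, that a simple theory eliminating quantifiers in a finite relational language has finite rank and is one-based. The proof uses only the basic theory of forking, and no groups appear in it.

Finite rank comes from a pigeonhole argument with local ranks. One-basedness comes from a construction which turns a family of plane curves of rank $d\geq 2$ into a family of larger rank. The construction works in every simple theory, so it also proves Kim's pseudolinearity conjecture for types of $\SU$-rank one.
\end{abstract}

\maketitle

\tableofcontents

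\section{Introduction}

In a simple theory, a Morley sequence remembers the type it came from, up to nonforking extension. A theory with few indiscernible sequences therefore has few kinds of forking. Baldwin, Freitag and Mutchnik \cite{BFM} used this principle, together with the group configuration theorem and several other structural results, to settle the main question about simple homogeneous structures. The purpose of this paper is to show that the principle suffices on its own: the rest of the proof can be done by counting ranks. We first describe the theorem, and then the geometric problem which lies behind it.

\subsection{Homogeneous structures and the Koponen conjecture}

Koponen conjectured that simple structures which are homogeneous in a finite relational language are supersimple of finite rank, and asked whether they are one-based. She treated binary languages \cite{Kop16}, and ternary languages under the assumption of supersimplicity \cite{Kop19}. Conant \cite{Con} treated free amalgamation classes, and Palac\'in \cite{Pal} obtained cases from higher amalgamation. The full statement is \cite[Theorem 6.2]{BFM}:

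\begin{theorem}[Baldwin, Freitag, Mutchnik]\label{main}
If a simple theory eliminates quantifiers in a finite relational language, then it is supersimple of finite $\SU$-rank and one-based.
\end{theorem}

The argument of \cite{BFM}, which is the only earlier proof we know, starts from the observation that such a theory has finitely many types of indiscernible sequences of $n$-tuples. Supersimplicity is proved by a transfinite construction and a compactness argument, using a new invariant called resolvability. One-basedness is then deduced from the work of Toma\v{s}i\'c and Wagner \cite{TW} on pseudolinearity, which rests on the group configuration theorem for simple theories \cite{BTW}. This step also uses Macpherson's theorem that these structures interpret no infinite group \cite{Mac}, and results of Koponen on nontrivial regular types and trivial forking \cite{Kop17,Kop19}.

We start from the same observation, and use none of these other results. The type of a Morley sequence determines the local ranks of its limit type, and this bounds the length of forking chains at once. It also bounds the ranks of canonical bases. What remains is to show that a finite rank theory with such bounds is one-based.

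\subsection{Pseudolinearity}

A type $p$ of rank one is pseudolinear if the canonical bases of plane curves on $p$ have bounded rank, and linear if the bound is $1$. In stable theories, pseudolinear types are linear by work of Buechler and Hrushovski \cite{Bue}; see \cite[Chapter 5]{Pil}. Toma\v{s}i\'c and Wagner \cite{TW} proved the same in $\omega$-categorical simple theories. The proofs in \cite{Pil} and \cite{TW} build a group from a family of curves of maximal rank, and then show that this group cannot exist. For arbitrary simple theories, the statement is Kim's pseudolinearity conjecture (\cite{Kim10}; see \cite[Conjecture 4.1]{BFM}). It still appears as a hypothesis in \cite{Mut}.

Our main new ingredient is Theorem \ref{growth}. From any plane curve of rank $d\geq 2$, it directly constructs a plane curve of larger rank. This replaces the group theory in the proof of Theorem \ref{main}, and proves Kim's conjecture as well (Corollary \ref{pseudo}).

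\subsection{Organization of the paper}

Section \ref{sec:ranks} lists the textbook facts that we use, and bounds the ranks of types and canonical bases. Section \ref{sec:curves} shows that a failure of one-basedness is witnessed by a plane curve. Section \ref{sec:growth} constructs plane curves of larger rank. Section \ref{sec:kop} combines these three results.

\section{Ranks, canonical bases, and indiscernible sequences}\label{sec:ranks}

\subsection{Conventions and standard facts}

Throughout, $T$ is a complete simple theory, and we work in a monster model. Elements and small sets may be hyperimaginary unless they are called real. We write $\bdd$ for bounded closure. Two elements are \emph{interbounded over $A$} if each lies in the bounded closure of $A$ and the other. Besides the usual calculus of nonforking independence, we use only the following; see \cite{Wag} or \cite{Kim14}.

\begin{fact}\label{facts}\leavevmode
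\begin{enumerate}
\item \emph{Local ranks.} For a finite real tuple $a$ and real sets $A\subseteq B$, we have $a\ind_A B$ if and only if $D(\tp(a/A),\varphi,k)=D(\tp(a/B),\varphi,k)$ for all $\varphi$ and $k$. These ranks are invariant under automorphisms.
\item \emph{Lascar's equality.} When the ranks are finite, $\SU(ab/A)=\SU(a/Ab)+\SU(b/A)$, and $a\ind_A B$ if and only if $\SU(a/AB)=\SU(a/A)$. Also, $\SU(a/A)=0$ if and only if $a\in\bdd(A)$.
\item \emph{Canonical bases.} The canonical base $\Cb(a/B)$ of the Lascar strong type of $a$ over $B$ lies in $\bdd(B)$. For $A\subseteq\bdd(B)$, we have $a\ind_A B$ if and only if $\Cb(a/B)\in\bdd(A)$.
\item \emph{The independence theorem.} Let $A=\bdd(A)$ and $p\in S(A)$, and let $b_0,\dots,b_m$ be independent over $A$. If $p_j\in S(Ab_j)$ is a nonforking extension of $p$ for each $j$, then $\bigcup_j p_j$ has a realization independent from $b_0\dots b_m$ over $A$.
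\end{enumerate}
\end{fact}

By (3), passing to a nonforking extension does not change the canonical base, up to interboundedness. Also, if $a'\in\bdd(a)$ then $\Cb(a'/B)\in\bdd(\Cb(a/B))$.

We say that $T$ has \emph{finite rank} if every finite real tuple has finite $\SU$-rank; such a theory is supersimple. It is \emph{one-based} if $\Cb(a/B)\in\bdd(a)$ for every finite real tuple $a$ and every $B$. This is equivalent to requiring that any two sets are independent over the intersection of their bounded closures.

\begin{definition}
An element has \emph{length at most $n$} if it lies in the bounded closure of a real $n$-tuple.
\end{definition}

\begin{remark}\label{length}
Suppose that $T$ has finite rank. Then elements of finite length have finite rank. Moreover, if $a$ has finite length, then so does $\Cb(a/B)$. Indeed, we may assume that $a$ is a finite real tuple and, after a nonforking extension, that $B$ is a model. Then $a\ind_{B_0}B$ for some finite $B_0\subseteq B$, and $\Cb(a/B)\in\bdd(B_0)$.
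\end{remark}

\subsection{Counting indiscernible sequences}

\begin{definition}
The theory $T$ has \emph{few indiscernible sequences} if, for each $n$, the $\emptyset$-indiscernible sequences $(a_i)_{i<\omega}$ of real $n$-tuples realize only a finite number $N(n)$ of types over $\emptyset$.
\end{definition}

The idea of distinguishing indiscernible sequences by the $\SU$-ranks of their limit types, and of the canonical bases of those types, is from \cite[Sections 3 and 6]{BFM}. Our change is to use local ranks first. These are available before one knows that $T$ is supersimple.

\begin{prop}\label{bounds}
Suppose that $T$ has few indiscernible sequences.
\begin{enumerate}
\item Every real $n$-tuple has $\SU$-rank less than $N(n)$.
\item For each $n$ there is $K(n)<\omega$ such that $\SU(\Cb(a/B))\leq K(n)$ for all $B$ and all $a$ of length at most $n$.
\end{enumerate}
\end{prop}

\begin{proof}
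Let $a$ be a real $n$-tuple and $B$ a real set. Take a Morley sequence $(a_i)_{i\leq\omega}$ over $B$ with $a_\omega=a$, and let $I=(a_i)_{i<\omega}$. Then $a\ind_B I$. Also $a\ind_I B$, since $\tp(a/BI)$ is finitely satisfiable in $I$. So $\tp(a/B)$ and $\tp(a/I)$ have a common nonforking extension. By indiscernibility, $\tp(I)$ determines $\tp(Ia)$. It therefore determines both
\[
\text{the function }(\varphi,k)\mapsto D(\tp(a/B),\varphi,k)
\qquad\text{and}\qquad \SU(\Cb(a/B)).
\]
Hence each of these invariants takes at most $N(n)$ values as $a$ and $B$ vary.

By Fact \ref{facts}(1), the types in a chain of forking extensions have pairwise distinct values of the first invariant. So such a chain has at most $N(n)$ members, which proves (1).

By (1) and Remark \ref{length}, the finitely many values of the second invariant are all finite. Let $K(n)$ be the largest. This proves (2) for real $a$ and $B$. The general case follows, since we may replace $a$ by a real $n$-tuple over which it is bounded, and then pass to a nonforking extension over a model.
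\end{proof}

\section{Hypersurfaces and plane curves}\label{sec:curves}

\subsection{Basic properties}

\begin{definition}
Let $\SU(a/A)=n<\omega$. An element $c$ of finite rank over $A$ is a \emph{hypersurface through $a$ over $A$} if
\[
\SU(a/Ac)=n-1\qquad\text{and}\qquad c\in\bdd(A\,\Cb(a/Ac)).
\]
The \emph{rank} of the hypersurface is $\SU(c/A)$. When $n=2$ we call $c$ a \emph{curve}. It is a \emph{plane curve} if moreover $a=xy$ with $\SU(x/A)=\SU(y/A)=1$.
\end{definition}

Thus the rank of $c$ is the number of parameters in the family to which $c$ belongs. If it equals $d$, then $\SU(c/Aa)=d-1$ by Lascar's equality.

Two observations follow from Fact \ref{facts}(3). First, if $B\supseteq A$ and $\SU(a/B)=n-1$, then $\Cb(a/B)$ is a hypersurface through $a$ over $A$, provided that it has finite rank over $A$. Second, the definition is unaffected if $a$ is replaced by an element interbounded with it over $A$.

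The last part of the next lemma says that $d$ generic points determine a hypersurface of rank $d$. This is a familiar argument; compare \cite[Section 3.2]{BFM} and \cite{Kim10}.

\begin{lemma}\label{basic}
Let $c$ be a hypersurface of rank $d$ through $a$ over $A$. Let $n=\SU(a/A)$ and $B\supseteq A$.
\begin{enumerate}
\item If $\SU(a/B)=\SU(a/Bc)=n-1$, then $c\in\bdd(B)$.
\item If $a\ind_A B$ and $a\ind_{Ac}B$, then $c$ is a hypersurface through $a$ over $B$.
\item Let $j\leq d$, and let $a_1,\dots,a_j$ be $Ac$-independent realizations of $\tp(a/Ac)$. Then they are independent over $A$, and $\SU(c/Aa_1\dots a_j)=d-j$.
\end{enumerate}
\end{lemma}

\begin{proof}
In both (1) and (2) we have $a\ind_{Ac}B$, so $\Cb(a/Ac)$ and $\Cb(a/Bc)$ are interbounded. This gives (2). In (1) we also have $a\ind_B c$, so these canonical bases lie in $\bdd(B)$, and hence so does $c$.

We prove (3) by induction. Suppose it holds for some $j<d$, and put $B=Aa_1\dots a_j$. Then $c\notin\bdd(B)$ and $\SU(a_{j+1}/Bc)=n-1$, so (1) gives $\SU(a_{j+1}/B)=n$. Thus $a_{j+1}\ind_A B$, and Lascar's equality gives $\SU(c/Ba_{j+1})=\SU(c/B)-1$.
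\end{proof}

\subsection{Reduction to plane curves}

That one-basedness in finite rank is controlled by types of rank one is classical; see \cite[Chapter 2]{Pil}, \cite{HKP} and \cite{dPK}. We give a direct proof of the form we need.

\begin{prop}\label{reduction}
Suppose that $T$ has finite rank and is not one-based. Then there are elements $x,y$ of finite length and, over some set, a plane curve of rank at least $2$ through $xy$.
\end{prop}

\begin{proof}
All canonical bases below have finite length and finite rank, by Remark \ref{length}.

\smallskip
\emph{Step 1: a hypersurface of rank at least $2$.}
Take a finite real tuple $a$ and a canonical base $b=\Cb(a/B_0)$ with $b\notin\bdd(a)$. Put $A=\bdd(a)\cap\bdd(b)$. Then $a\nind_A b$ by Fact \ref{facts}(3).

Among the sets $B\supseteq A$ with $a\ind_A B$ and $a\ind_b B$, of which $A$ is one, choose $B$ with $\SU(b/B)$ least. Since $a\nind_A b$, we have $b\notin\bdd(B)$. So there is $B'\supseteq B$ with $\SU(b/B')=\SU(b/B)-1$, and we may take $a\ind_{Bb}B'$. Then $a\ind_b B'$, so $a\nind_A B'$ by minimality. On the other hand, $\SU(ab/B')=\SU(ab/B)-1$, and therefore
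\[
\SU(a/B')=\SU(ab/B')-\SU(b/aB')\geq\SU(ab/B)-1-\SU(b/aB)=\SU(a/A)-1.
\]
So $c=\Cb(a/B')$ is a hypersurface through $a$ over $A$, say of rank $d$. If $d=1$, then $c\in\bdd(Aa)=\bdd(a)$. As $a\ind_b c$, this gives $c\in\bdd(b)$, so $c\in A$, which is absurd. Thus $d\geq 2$.

\smallskip
\emph{Step 2: a curve of rank at least $2$.}
Take $Ac$-independent realizations $a_1,\dots,a_{d-2},a$ of $\tp(a/Ac)$, and add $a_1,\dots,a_{d-2}$ to $A$. By Lemma \ref{basic}(2) and (3), $c$ is still a hypersurface through $a$ over $A$, and now $\SU(c/A)=2$ and $\SU(c/Aa)=1$.

We now regard $c$ as a point. The element $g=\Cb(c/Aa)$ is a curve through $c$ over $A$, say of rank $m$. Suppose $m=1$. Then $g\in\bdd(Ac)$, and as $a\ind_{Ag}c$, we get
\[
\SU(a/Ag)=\SU(a/Agc)=\SU(a/A)-1.
\]
Lemma \ref{basic}(1) gives $c\in\bdd(Ag)$, whereas $\SU(c/Ag)=1$. Thus $m\geq 2$.

\smallskip
\emph{Step 3: coordinates.}
Let $o=c_1\dots c_{m-1}$, where $c_1,\dots,c_{m-1},c$ are $Ag$-independent realizations of $\tp(c/Ag)$. By Lemma \ref{basic}(3),
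\[
o\ind_A c,\qquad \SU(g/Ao)=1,\qquad g\in\bdd(Aoc).
\]
Choose realizations $xo_1$ and $yo_2$ of $\tp(go/Ac)$ such that $g$, $xo_1$, $yo_2$ are independent over $Ac$. In particular, $x$ and $y$ are curves through $c$ over $A$, and have finite length.

We claim that $c\in\bdd(Axy)$. Otherwise $\SU(c/Ax)=\SU(c/Axy)=1$, so Lemma \ref{basic}(1), applied to the curve $y$, gives $y\in\bdd(Ax)$. Since $x\ind_{Ac}y$, it follows that $y\in\bdd(Ac)$. But $\SU(y/Ac)=m-1>0$.

Put $A'=Ao_1o_2$. By transitivity, $cg\ind_A A'$, so $g$ is a curve of rank $m$ through $c$ over $A'$. Over $A'$, the pair $xy$ is interbounded with $c$, so it has rank $2$. Each of $x$ and $y$ has rank at most $1$ over $A'$, hence exactly $1$. So $g$ is a plane curve of rank $m$ through $xy$ over $A'$.
\end{proof}

\section{Nonlinear types have plane curves of unbounded rank}\label{sec:growth}

In this section $T$ is an arbitrary simple theory.

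\begin{theorem}\label{growth}
Let $c$ be a plane curve of rank $d\geq 2$ through $xy$ over $A$. Then there are $t\equiv_A x$ and a plane curve of rank greater than $d$ through $tx$ over $A$.
\end{theorem}

The construction is easiest to see for lines.

\begin{example}
Work in an algebraically closed field, and let $c$ be the generic line $y=\alpha x+\beta$, so that $d=2$. This line is determined by its values $y_1,y_2$ at two fixed arguments $x_1,x_2$. Let $y,y_1,y_2$ all vary as generic affine functions of a new variable $t$. Then $\alpha$ and $\beta$ are affine functions of $t$, and
\[
x=\frac{y(t)-\beta(t)}{\alpha(t)}
\]
is a generic fractional linear function of $t$. Its graph is a plane curve of rank $3$.
\end{example}

In general, we make the same construction and suppose that the new curve has rank at most $d$. Then the value of $x$ at one time can be interpolated from its values at $d$ other times. This will let us describe a copy of $c$ with only $d-1$ parameters. The argument is modeled on the proof, in universal algebra, that operations commuting with a Mal'cev operation satisfy the term condition (see \cite{FM}). Here interpolation plays the part of the Mal'cev operation.

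\begin{proof}[Proof of Theorem \ref{growth}]
We may assume $A=\bdd(A)$. We work over $A$ and omit it from the notation.

If $x\in\bdd(c)$, then Lemma \ref{basic}(1) with $B=Ax$ gives $c\in\bdd(x)$, contradicting $d\geq 2$. The same applies to $y$. So each of $x$ and $y$ is independent from $c$, and they are interbounded over $c$.

\smallskip
\emph{Step 1: the construction.}
Choose realizations $x_1y_1,\dots,x_dy_d$ of $\tp(xy/c)$ which, together with $xy$, are independent over $c$. Put $y_0=y$. By Lemma \ref{basic}(3), $c\in\bdd(x_1y_1\dots x_dy_d)$ and $\SU(x_1y_1\dots x_dy_d)=2d$. Moreover, $y_0$ is independent from $c\,x_1y_1\dots x_dy_d$. So $x_1,\dots,x_d,y_0,\dots,y_d$ are independent.

By the independence theorem and extension, there is $t$, independent from everything chosen so far, with $ty_j\equiv xy$ for $0\leq j\leq d$. For $j=0,\dots,d$ in turn, choose $f_j$ with $ty_jf_j\equiv xyc$, independent over $ty_j$ from everything chosen before it. Put
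\[
F=x_1\dots x_d\,f_0\dots f_d.
\]
We have $y_j\in\bdd(tf_j)$ and $\SU(f_j/ty_j)=d-1$. Hence
\[
\SU(tF)=\SU(tFy_0\dots y_d)=(2d+2)+(d+1)(d-1)=1+d+(d+1)d.
\]
This is the sum of the ranks of $t,x_1,\dots,x_d,f_0,\dots,f_d$, so these elements are independent.

The set $\bdd(tF)$ contains each $y_j$, hence $c$, and hence $x$. So $\SU(tx/F)=1$, while $\SU(tx)=2$. Therefore $e=\Cb(tx/F)$ is a plane curve through $tx$; it has finite rank because $F$ does. Since $t\ind e$, we have $x\in\bdd(te)$. Suppose, for a contradiction, that $\SU(e)\leq d$.

\smallskip
\emph{Step 2: interpolation.}
Take $F$-independent realizations
\[
t^i\,x^i\,y^i_0\dots y^i_d\,c^i\qquad(0\leq i\leq d)
\]
of $\tp(t\,x\,y_0\dots y_d\,c/\bdd(F))$. Write $y^i$ for $y^i_0$, so that $c^i$ is a plane curve through $x^iy^i$. The elements $t^0,\dots,t^d,x_1,\dots,x_d,f_0,\dots,f_d$ are independent. So, over
\[
E=t^0\dots t^d\,x_1\dots x_d,
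\]
the curves $f_0,\dots,f_d$ are independent and each has rank $d$.

Because the $t^i$ are independent over $e$ and $x^i\in\bdd(t^ie)$, the points $t^ix^i$ are independent over $e$. Likewise, for each $j$, the points $t^iy^i_j$ are independent over $f_j$. Lemma \ref{basic}(3) now gives the following.
\begin{enumerate}
\item[(a)] $e\in\bdd(Ex^1\dots x^d)$, and so $x^0\in\bdd(Ex^1\dots x^d)$.
\item[(b)] For each $j$, any $d$ of the elements $y^0_j,\dots,y^d_j$ are together interbounded with $f_j$ over $E$. As $\SU(f_j/E)=d$, these $d$ elements are independent and of rank $1$ over $E$.
\item[(c)] For each $i$, the curve $c^i$ is interbounded with $y^i_1\dots y^i_d$ over $E$. In particular, $c^i\in\bdd(Ef_1\dots f_d)$.
\end{enumerate}
Since $d\geq 2$, (b) shows that $y^0_j$ and $y^1_j$ are independent over $E$ for each $j$. Using (b), (c) and the independence of the $f_j$ over $E$, we obtain
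\begin{gather}
\SU(c^0/E\,c^1y^2\dots y^d)=d,\label{eq:rank}\\
y^0\notin\bdd(E\,f_1\dots f_d\,y^2\dots y^d).\label{eq:free}
\end{gather}

\smallskip
\emph{Step 3: the contradiction.}
Put
\[
B=E\,c^1\,y^2\dots y^d\,x^2\dots x^d.
\]
The set $\bdd(By^0)$ contains $y^1$ by (b). It then contains $x^1$, because $x^1\in\bdd(c^1y^1)$. It then contains $x^0$ by (a). So $\SU(x^0y^0/B)\leq 1$.

On the other hand, (c) and $x^i\in\bdd(c^iy^i)$ show that $Bc^0\subseteq\bdd(E\,f_1\dots f_d\,y^2\dots y^d)$. So $y^0\notin\bdd(Bc^0)$ by \eqref{eq:free}. Consequently
\[
\SU(x^0y^0/B)=\SU(x^0y^0/Bc^0)=1,
\]
and Lemma \ref{basic}(1) gives $c^0\in\bdd(B)$. Together with \eqref{eq:rank}, this yields
\[
d=\SU(c^0/E\,c^1y^2\dots y^d)\leq\SU(x^2\dots x^d)\leq d-1,
\]
a contradiction.
\end{proof}

Let $p\in S(A)$ have $\SU$-rank $1$, and let $k<\omega$. Recall that $p$ is \emph{$k$-linear} if $k$ is the maximum of $\SU(\Cb(xy/B)/A)$, taken over $A$-independent realizations $x,y$ of $p$ and sets $B\supseteq A$ with $\SU(xy/B)=1$.

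\begin{cor}[The pseudolinearity conjecture]\label{pseudo}
In a simple theory, if a type of $\SU$-rank $1$ is $k$-linear, then $k=1$.
\end{cor}

\begin{proof}
A canonical base attaining the maximum is a plane curve of rank $k$. If $k\geq 2$, Theorem \ref{growth} gives a plane curve of larger rank through two realizations of the same type.
\end{proof}

\section{The Koponen conjecture}\label{sec:kop}

We prove Theorem \ref{main} in a slightly more general form.

\begin{theorem}\label{general}
A simple theory with few indiscernible sequences has finite rank and is one-based.
\end{theorem}

\begin{proof}
The theory has finite rank by Proposition \ref{bounds}(1). Suppose that it is not one-based. By Proposition \ref{reduction}, there is a plane curve of rank at least $2$ through some $xy$ over some $A$, where $x$ has length at most $n$ for some $n$. Applying Theorem \ref{growth} repeatedly, we get plane curves $e$ over $A$ of arbitrarily large rank, each through a pair $uv$ of realizations of $\tp(x/A)$. Such a pair has length at most $2n$. So by Proposition \ref{bounds}(2),
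\[
\SU(e/A)\leq\SU(\Cb(uv/Ae))\leq K(2n),
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $k\geq 2$ bound the arities of the relation symbols. An atomic formula involves at most $k$ terms of a sequence. By quantifier elimination, the type of an indiscernible sequence of $n$-tuples is therefore determined by the quantifier-free type of its first $k$ terms. Since the language is finite and relational, there are finitely many such types. (This is \cite[Lemma 6.6]{BFM}.) So Theorem \ref{general} applies.
\end{proof}

\begin{remark}
The proof shows that an $n$-tuple has $\SU$-rank less than $|S_{kn}(\emptyset)|$. For $k=2$ and $n=1$, this recovers Koponen's bound for binary structures \cite{Kop16}. Since supersimple theories eliminate hyperimaginaries \cite{BPW}, the conclusion of Theorem \ref{main} also holds with $\mathrm{acl}^{eq}$ in place of $\bdd$.
\end{remark}

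\begin{remark}
The proof in \cite{BFM} reaches one-basedness by first showing that forking is trivial. Ours does not pass through triviality, which in fact fails under the hypothesis of Theorem \ref{general}: an infinite vector space over a finite field has few indiscernible sequences. In the setting of Theorem \ref{main}, triviality can be deduced afterwards from one-basedness, using \cite{dPK} and \cite{Mac}; see \cite[Fact 2.7]{Kop17}.
\end{remark}

\end{document}
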